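\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\eps{{\varepsilon}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\pk}{\mathsf{p}_k}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Moment Analysis for Scalar Advection in the Rough White-Noise Regime:\\
Persistent Anisotropy and the Values of the Scaling Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a passive scalar with a mean gradient in the Kraichnan model of turbulent advection, in any dimension $d\geq 2$. We analyze the moment equation of any fixed order in the regime where the roughness exponent $\xi$ of the velocity is small, uniformly in the molecular diffusivity. We prove that each angular component of the stationary structure function has a scaling exponent, and that this exponent agrees up to $O(\xi^2)$ with the value predicted by formal perturbation theory. We give three applications. First, anisotropy persists at small scales: in dimensions two and three the normalized fifth moment of the scalar increment diverges as a power law. Second, we find the rate at which the even moments depart from the Gaussian summation rule. Third, we prove the Gaw\c{e}dzki--Kupiainen formula for a randomly forced scalar and show that its exponents coincide with those produced by a mean gradient.
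\end{abstract}

\section{Introduction}

A turbulent flow that carries heat or a dye is usually fed at large scales in an anisotropic way, for instance through a mean temperature gradient. Kolmogorov's hypothesis of local isotropy asserts that the preferred direction is forgotten at small scales. Odd moments of the scalar increment vanish in an isotropic state, so the hypothesis predicts that they become negligible, when normalized by the variance, as the separation and the diffusivity decrease. Experiments contradict this prediction \cite{sreeni,warhaft,ss00}. In the simulations of \cite{celani} the normalized third moment decays slowly and the normalized fifth moment grows toward small scales. This persistence of anisotropy is one of the basic facts that a theory of scalar turbulence has to explain.

The standard model for such questions is due to Kraichnan \cite{kr68}. The velocity is Gaussian, incompressible and white in time, and its increments over a short distance $r$ have a variance of order $r^\xi$. The moments of the scalar then satisfy a closed equation at each order. The second-order equation can be solved. The higher-order equations were studied in 1995 by formal expansions of their homogeneous solutions, or zero modes, for small $\xi$ \cite{gk}, for large dimension $d$ \cite{cfkl}, and for nearly smooth flows \cite{ss95}. The first of these expansions predicts that the component of angular degree $\ell$ of the $N$th moment of the increment behaves like $r^{\zeta_{N,\ell}}$, with
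\begin{equation}
\label{eq:pred}
\begin{split}
\zeta_{N,\ell}&=N-\beta_{N,\ell}\,\xi+O(\xi^2),\\
\beta_{N,\ell}&:=\frac{N(N+d)}{2(d+2)}-\frac{(d+1)\,\ell(\ell+d-2)}{2(d-1)(d+2)} .
\end{split}
\end{equation}
This formula is due to Gaw\c{e}dzki and Kupiainen \cite{gk} for $(N,\ell)=(4,0)$, to Bernard, Gaw\c{e}dzki and Kupiainen \cite{bgk96} for $\ell=0$, and to Pumir \cite{pumir} for $(N,\ell)=(3,1)$. The general case was obtained by diagrammatic methods in \cite{aav,antonov,arad}, where the consequences for anisotropy are discussed. We refer to \cite{fgv} for a review and to \cite{fmv,lct} for simulations.

These derivations are not proofs. The perturbation is singular, because the moment equation degenerates when two points meet, however small $\xi$ is. The expansion generates powers of $\xi\log r$, whereas the exponent is defined by the limit $r\to0$ at fixed $\xi$. One also has to show that the formal zero mode enters the solution with a nonzero amplitude. This last point is especially delicate for odd moments, which have no a priori sign.

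On the mathematical side, the model was constructed by Le Jan and Raimond \cite{ljr02,ljr04}, and the degenerate moment equations were studied by Eyink and Xin \cite{ex} and by Hakulinen \cite{haku}, who proved existence, continuity and upper bounds for the stationary correlation functions. Recent work gives sharp results on anomalous dissipation and regularization at the level of second moments \cite{ggm,dgp,rowan}; see also the survey \cite{drivas}. For a time-independent flow with a small scaling parameter, superdiffusion and H\"older regularity are proved by renormalization in \cite{abk}. We know of no published proof of (\ref{eq:pred}) for any $N\geq3$, or of the persistence of anisotropy in this model. Here we prove both.

Our starting point is an idea that Garnier and S\o lna \cite{gs} used for the fourth moment of the It\^o--Schr\"odinger equation, and that Bal and Nair \cite{bn} extended to all moments. The closed moment equation is a free equation perturbed by pair interactions. When the randomness lives on scales much smaller than that of the solution, one can write an explicit approximate solution built from products. The remainder is then estimated in $L^1$, where the exact evolution is bounded, and no pointwise control is needed. For small $\xi$ the Kraichnan model is in such a regime at every scale, since each octave supplies only a fraction $O(\xi)$ of the relative diffusivity. We prove an $L^1$ estimate of this type over one octave, in physical rather than Fourier variables, and we iterate it over an unbounded number of octaves. The iteration follows the renormalization method for parabolic equations of Bricmont, Kupiainen and Lin \cite{bkl}. The description of structure functions by expanding groups of particles comes from \cite{bgk98,fmv}.

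Section \ref{sec:model} presents the model and Section \ref{sec:main} summarizes the results. Sections \ref{sec:mom} and \ref{sec:ang} contain the moment equations and their angular decomposition. Section \ref{sec:regime} introduces the rough regime and gives the expansion of the moments, which is proved in the appendices. The main result, Proposition \ref{prop:main}, is derived from it in Section \ref{sec:exp}. The applications concern the odd moments (Section \ref{sec:odd}), the even moments (Section \ref{sec:even}), and the forced scalar (Section \ref{sec:forced}).

\section{The White-Noise Advection Model}
\label{sec:model}

Let $d\geq2$ and $0<\xi\leq1/4$. Let $W(t,x)$ be a centered Gaussian vector field on $[0,\infty)\times\RR^d$ with $\EE[W(t,x)\otimes W(s,y)]=\min(t,s)\,\sC(x-y)$, where
\begin{equation}
\label{def:C}
\sC(x):=c_\xi\int_{\RR^d}\frac{\cos(k\cdot x)\,\pk}{(1+|k|^2)^{(d+\xi)/2}}\,dk,
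\qquad \pk:=I-\frac{k\otimes k}{|k|^2}.
\end{equation}
We choose $c_\xi$ so that $\sC(0)=I$. At $x=0$ the radial integral equals $1/\xi+O(1)$, and therefore
\begin{equation}
\label{eq:cxi}
c_\xi\,|\Sp|=\frac{d}{d-1}\,\xi+O(\xi^2).
\end{equation}
We write $\sD:=I-\sC$. As $L\to0$, $L^{-\xi}\sD(Lx)$ converges to the homogeneous function
\begin{equation}
\label{def:Dstar}
\sD_*(x):=c_\xi\int_{\RR^d}\big(1-\cos(k\cdot x)\big)\,\pk\,|k|^{-d-\xi}\,dk .
\end{equation}

For $0<\kappa\leq1$ and a unit vector $g$, the scalar solves
\begin{equation}
\label{eq:model}
d\theta+\nabla\theta\cdot\circ\, dW=\frac{\kappa}{2}\Delta\theta\,dt,\qquad \theta(0,x)=g\cdot x .
\end{equation}
This Stratonovich equation stands for the It\^o equation in which $\kappa$ is replaced by $1+\kappa$. The mean of $\theta$ is $g\cdot x$ at all times. In these units $1/\kappa$ is the P\'eclet number and the inertial range is $\kappa^{1/\xi}\ll r\ll1$.

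We use the solution adapted to $W$ constructed in \cite{ljr02,ljr04}. It is described by random probability kernels $K_t(x,dy)$, the laws of the backward trajectories given the velocity. We need the following three properties.
\begin{itemize}
\item[(K1)] For each $t$, the field $\theta(t,\cdot)$ has the law of $x\mapsto\int\theta(0,y)K_t(x,dy)$.
\item[(K2)] $\EE[K_t(x_1,\cdot)\otimes\cdots\otimes K_t(x_N,\cdot)]$ is the transition probability of the diffusion on $(\RR^d)^N$ with generator
\begin{equation}
\label{def:L}
\cL:=\frac{1+\kappa}{2}\sum_{i=1}^N\Delta_i+\sum_{i<j}\sC(x_{ij}):\nabla_i\otimes\nabla_j,
\qquad x_{ij}:=x_i-x_j .
\end{equation}
\item[(K3)] $K_{t+s}=K_tK'_s$, where $K'_s$ has the law of $K_s$ and is independent of $(K_u)_{u\leq t}$.
\end{itemize}
Since $\kappa>0$, the operator $\cL$ is uniformly elliptic with bounded continuous coefficients, so it determines a unique diffusion \cite{sv}. All our estimates are uniform in $\kappa$.

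\section{Main Result and Persistent Anisotropy}
\label{sec:main}

For $0<r\leq1$ and $\omega\in\Sp$ the structure function of order $N\geq2$ is
$$
S_N(t,r\omega):=\EE\big[\big(\theta(t,r\omega)-\theta(t,0)\big)^N\big].
$$
Let $P_\ell$ be the zonal spherical polynomial of degree $\ell$ in dimension $d$, normalized by $P_\ell(1)=1$. It is a Chebyshev polynomial for $d=2$ and a Legendre polynomial for $d=3$. We have $u^N=\sum_\ell c_{N,\ell}P_\ell(u)$ with $c_{N,\ell}>0$. Here and below $\ell$ runs over the nonnegative integers $N,N-2,\ldots$

We show that, when $\xi$ is below a threshold $\xi_0(d,N)>0$, the structure function has a limit as $t\to\infty$, of the form
\begin{equation}
\label{eq:summary}
S_N(r\omega)=r^N\sum_\ell c_{N,\ell}\,(\kappa+r^\xi)^{-b_{N,\ell}+o(1)}P_\ell(g\cdot\omega),
\qquad b_{N,\ell}=\beta_{N,\ell}+O(\xi).
\end{equation}
The numbers $b_{N,\ell}$ do not depend on $r$ or $\kappa$, and $o(1)$ refers to the limit $\kappa+r^\xi\to0$ at fixed $\xi$. In the inertial range this is (\ref{eq:pred}), with $\zeta_{N,\ell}=N-\xi b_{N,\ell}$. The formula also holds for arbitrarily small $r$ below the diffusive scale. There it gives the moments of the difference quotients of $\theta$ as powers of the P\'eclet number.

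In dimension three, for example, (\ref{eq:summary}) implies
$$
\frac{S_3}{S_2^{3/2}}=(g\cdot\omega)\,(\kappa+r^\xi)^{\frac1{10}+O(\xi)+o(1)},\qquad
\frac{S_5}{S_2^{5/2}}=(g\cdot\omega)\,(\kappa+r^\xi)^{-\frac{11}{10}+O(\xi)+o(1)} .
$$
The skewness decays slowly, while the normalized fifth moment diverges with the sign imposed by the mean gradient.

From now on $C$ and $c$ denote positive constants that depend only on $d$ and $N$, unless another dependence is indicated. We write $\la z\ra:=(1+|z|^2)^{1/2}$, and $\la\nu,F\ra:=\int F\,d\nu$ for a signed measure $\nu$.

\section{The General Moment Equations}
\label{sec:mom}

The increment of the scalar is carried by the random signed measure $\mu_t$, whose $N$th moment we denote by $M_t^\omega$:
\begin{equation}
\label{def:M}
\mu_t:=K_t(r\omega,\cdot)-K_t(0,\cdot),\qquad M_t^\omega:=\EE\big[\mu_t^{\otimes N}\big].
\end{equation}
By (K2), $M_t^\omega$ is obtained by running the diffusion (\ref{def:L}) from the signed measure $(\delta_{r\omega}-\delta_0)^{\otimes N}$. Together with (K1) this gives, for any polynomial $F$,
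\begin{equation}
\label{eq:closed}
\frac{d}{dt}\la M_t^\omega,F\ra=\la M_t^\omega,\cL F\ra,
\qquad
S_N(t,r\omega)=\Big\la M_t^\omega,\prod_{i=1}^N g\cdot x_i\Big\ra .
\end{equation}
The measure $M_t^\omega$ is symmetric in the $N$ points. Because $\mu_t$ has total mass zero, it obeys the following cancellation rule for functions of polynomial growth:
\begin{equation}
\label{eq:cancel}
\la M_t^\omega,F\ra=0\quad\mbox{if $F$ does not depend on one of the points } x_1,\ldots,x_N .
\end{equation}
In particular, the only monomials of degree at most $N$ that can have a nonzero integral are those that are linear in each point.

\section{The Angular Components}
\label{sec:ang}

The right-hand side of the second identity in (\ref{eq:closed}) is a homogeneous polynomial of degree $N$ in $g$. It is unchanged when the same orthogonal map acts on $g$ and $\omega$. For unit $g$ it can therefore be written as
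\begin{equation}
\label{def:a}
S_N(t,r\omega)=r^N\sum_\ell a_{N,\ell}(t,r,\kappa)\,c_{N,\ell}\,P_\ell(g\cdot\omega),
\qquad a_{N,\ell}(0,r,\kappa)=1 .
\end{equation}
We fix $\ell$ and abbreviate $a(t):=a_{N,\ell}(t,r,\kappa)$.

Let $d\omega$ be the normalized measure on the sphere and set $\lambda_p:=\int P_\ell(g\cdot\omega)(g\cdot\omega)^p\,d\omega$. The spherical Laplacian maps $(g\cdot\omega)^p$ to $p(p-1)(g\cdot\omega)^{p-2}-p(p+d-2)(g\cdot\omega)^p$, and it multiplies $P_\ell(g\cdot\omega)$ by $-\ell(\ell+d-2)$. Hence
\begin{equation}
\label{eq:rec}
p(p-1)\lambda_{p-2}=\big[p(p+d-2)-\ell(\ell+d-2)\big]\lambda_p,\qquad p\geq2 .
\end{equation}
Since $\lambda_\ell>0$, this shows that $\lambda_N>0$, which is the positivity of $c_{N,\ell}$.

Let $\phi_s$ be the centered Gaussian density on $\RR^d$ with covariance $sI$. We introduce the component of degree $\ell$ of the moment, and the explicit profile with which it will be compared:
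\begin{align}
M_t&:=\frac1{\lambda_N}\int P_\ell(g\cdot\omega)\,M_t^\omega\,d\omega,\\
\label{def:psi}
\bar\psi(x)&:=\frac1{\lambda_N}\int P_\ell(g\cdot\omega)\prod_{i=1}^N\big(-\omega\cdot\nabla\phi_1(x_i)\big)\,d\omega .
\end{align}
Both are symmetric and satisfy (\ref{eq:cancel}). For any unit vector $g'$ the Funk--Hecke formula gives
$$
\Big\la M_t,\prod_i g'\cdot x_i\Big\ra=r^Na(t)P_\ell(g\cdot g'),\qquad
\Big\la\bar\psi,\prod_i g'\cdot x_i\Big\ra=P_\ell(g\cdot g').
$$
By polarization and the cancellation rule we conclude that
\begin{equation}
\label{eq:match}
\la M_t,F\ra=r^Na(t)\,\la\bar\psi,F\ra\quad\mbox{for every polynomial $F$ of degree at most $N$.}
\end{equation}
Both sides vanish if the degree is less than $N$.

\section{The Rough Regime and the Expansion of the Moments}
\label{sec:regime}

We call rough regime the case in which $\xi$ is small and fixed. Only the relative positions of the points will matter. Let $X:=\{z\in(\RR^d)^N:\sum_iz_i=0\}$. We identify functions on $X$ with translation-invariant functions on $(\RR^d)^N$, and we denote by $\psi$ the image of the measure $\bar\psi(x)dx$ under the orthogonal projection onto $X$.

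For a length $L>0$ we define
\begin{equation}
\label{def:V}
h(L):=\min(L,1)^\xi,\qquad\sigma(L):=\kappa+h(L),\qquad
V_L(x):=\frac{h(L)I-\sD(Lx)}{\sigma(L)} .
\end{equation}
The operator $\frac12\sum_i\Delta_i+\sum_{i<j}\nabla_i\cdot\nabla_j$ vanishes on translation-invariant functions. We subtract $1-h(L)$ times this operator from $\cL$, and we measure lengths in units of $L$ and times in units of $L^2/\sigma(L)$. The generator of the relative positions becomes
\begin{equation}
\label{def:LL}
\cL_L=\frac12\Delta+\sum_{i<j}V_L(z_{ij}):\nabla_i\otimes\nabla_j=:\frac12A_L(z):\nabla^2\qquad\mbox{on } X .
\end{equation}
We denote its semigroup by $\cP^L_\tau$ and that of $\frac12\Delta$ by $\cG_\tau$. As shown in Appendix \ref{app:a}, the strength of the pair interaction $V_L$ at separations of order one is at most of the order of
\begin{equation}
\label{def:eps}
\eps(L):=\frac{\xi L^\xi}{\kappa+L^\xi}\quad\mbox{if }L\leq1,\qquad
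\eps(L):=\xi L^{-1/4}\quad\mbox{if }L>1 .
\end{equation}
Note that $\eps(L)\leq\xi$. The interaction is nevertheless not uniformly small, since $V_L(0)$ is close to $I$ in the inertial range.

We observe the moment along the sequence of scales and times
$$
L_n:=2^nr,\qquad t_0:=0,\qquad t_{n+1}:=t_n+3L_n^2/\sigma(L_n).
$$
We set $a_n:=a(t_n)$ and define signed measures $\nu_n$ on $X$ by
\begin{equation}
\label{def:nu}
\la\nu_n,F\ra:=2^{nN}\la M_{t_n},F(\cdot/L_n)\ra .
\end{equation}
The measure $\nu_0$ does not depend on $r$, $\kappa$ or $\xi$.

The amplitude $a$ satisfies an exact equation. Take $F=\prod_ig\cdot x_i$ in (\ref{eq:closed}). By symmetry all the pairs in $\cL F$ contribute as much as the pair $(1,2)$. By (\ref{eq:cancel}) we may add a constant matrix to $\sC$, and we may replace $x_i$ by $x_{i1}$ for $i\geq3$. After rescaling we obtain
\begin{equation}
\label{eq:amp}
\frac{d}{d\tau}\,a\Big(t_n+\frac{\tau L_n^2}{\sigma(L_n)}\Big)=\la\nu_n,\cP^{L_n}_\tau\Phi_{L_n}\ra,\qquad0\leq\tau\leq3,
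\end{equation}
where
\begin{equation}
\label{def:Phi}
\Phi_L(z):=\binom N2\,\big(g\cdot V_L(z_{12})g\big)\prod_{i=3}^Ng\cdot z_{i1}.
\end{equation}
We also set $\Psi_L:=\int_0^3\cG_\tau\Phi_L\,d\tau$.

Remainders are measured in a weighted $L^1$ norm, that is, a weighted total variation, and in a weaker norm:
$$
\|\nu\|:=\int_Xe^{|z|}\,|\nu|(dz),\qquad
\|\nu\|_{\rm w}:=\sup\big\{\la\nu,F\ra:\ |F|+|\nabla F|\leq e^{|z|}\big\}.
$$
The supremum is over locally Lipschitz functions. The next proposition says that the rescaled moment stays close to a multiple of $\psi$, with an error that is relative to that multiple and does not accumulate from scale to scale.

\begin{proposition}
\label{prop:exp}
There are $\xi_0>0$ and $C$, depending only on $d$ and $N$, such that for $\xi\leq\xi_0$, for $r,\kappa\in(0,1]$ and for all $n\geq0$ we have $a_n>0$ and
\begin{equation}
\label{eq:expansion}
\nu_n=a_n(\psi+y_n),\qquad\|y_n\|\leq C,\qquad\|y_n\|_{\rm w}\leq C\big(\xi+(3/4)^n\big).
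\end{equation}
The amplitude and the multipliers $\Lambda_n:=a_{n+1}/a_n$ satisfy
\begin{align}
\label{eq:mult1}
&|a(t)/a_n-1|\leq C\eps(L_n)\leq1/3\qquad\mbox{for }t_n\leq t\leq t_{n+1},\\
\label{eq:mult2}
&\big|\Lambda_n-1-\la\psi,\Psi_{L_n}\ra\big|\leq C\xi\big(\xi+(3/4)^n\big).
\end{align}
Moreover, for $H\geq1$ let $J_H$ be the interval of integers $n\geq0$ such that $L_n\leq1/H$ and $\kappa\leq L_n^\xi/H$. There are a number $\Lambda_*$ and a function $\eta$, which depend on $d,N,\ell,\xi$ but not on $r,\kappa$, such that $\eta(H)\to0$ as $H\to\infty$ and
\begin{equation}
\label{eq:mult3}
|\Lambda_n-\Lambda_*|\leq C(3/4)^{n-\min J_H}+\eta(H)\qquad\mbox{for }n\in J_H .
\end{equation}
\end{proposition}

The proof is given in Appendix \ref{app:b}. The positivity of $a_n$ at every scale is what excludes an accidental cancellation of the odd moments.

\section{The Scaling Exponents}
\label{sec:exp}

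We can now multiply the contributions of the successive scales.

\begin{proposition}
\label{prop:main}
Let $d\geq2$, $N\geq2$ and $0<\xi\leq\xi_0(d,N)$. For each $\ell$ the coefficient $a_{N,\ell}(t,r,\kappa)$ in (\ref{def:a}) converges as $t\to\infty$ to a finite positive limit $a_{N,\ell}(r,\kappa)$. The limit
\begin{equation}
\label{eq:b}
b_{N,\ell}:=\lim_{\kappa+r^\xi\to0}\frac{\log a_{N,\ell}(r,\kappa)}{|\log(\kappa+r^\xi)|}
\end{equation}
exists, and $|b_{N,\ell}-\beta_{N,\ell}|\leq C\xi$ with $\beta_{N,\ell}$ given by (\ref{eq:pred}).
\end{proposition}

\begin{proof}
The series $\sum_n\eps(L_n)$ converges. By (\ref{eq:mult1}), $a(t)$ tends to $a_\infty=\prod_{n\geq0}\Lambda_n\in(0,\infty)$.

We next compute $\Lambda_*$. Take $H=n$, $r=2^{-n}/H$ and $\kappa=r^\xi/H$, so that $J_H=\{0,\ldots,n\}$, and let $n\to\infty$. Then $\Lambda_n\to\Lambda_*$ by (\ref{eq:mult3}), and in particular $|\Lambda_*-1|\leq1/3$. Also $V_{L_n}\to V_*:=I-\sD_*$. By (\ref{eq:mult2}) and dominated convergence, using (\ref{eq:V1}) below,
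$$
\Lambda_*=1+\la\psi,\Psi_*\ra+O(\xi^2),
$$
where $\Psi_*$ is defined as $\Psi_L$ with $V_*$ in place of $V_L$.

The heat flow over a time $\tau$ replaces $\phi_1$ by $\phi_s$, $s=1+\tau$, in (\ref{def:psi}). Fix $\omega$ and integrate (\ref{def:Phi}) against the resulting product. Each point $i\geq3$ gives a factor $g\cdot\omega$. By (\ref{def:Dstar}) the first two points give
\begin{multline*}
c_\xi\int_{\RR^d}(\omega\cdot k)^2\,(g\cdot\pk g)\,e^{-s|k|^2}|k|^{-d-\xi}dk\\
=c_\xi|\Sp|\,\frac{\Gamma(1-\xi/2)}{2s^{1-\xi/2}}\;\frac{d+1-2(g\cdot\omega)^2}{d(d+2)} .
\end{multline*}
We integrate over $s\in[1,4]$ and over $\omega$, and we use (\ref{eq:cxi}):
$$
\la\psi,\Psi_*\ra=\xi\log2\;\frac{N(N-1)}{2(d-1)(d+2)}\Big[(d+1)\frac{\lambda_{N-2}}{\lambda_N}-2\Big]+O(\xi^2).
$$
With (\ref{eq:rec}) and the identity $(d+1)(N+d-2)-2(N-1)=(d-1)(N+d)$ this becomes
\begin{equation}
\label{eq:Lstar}
\Lambda_*=1+\beta_{N,\ell}\,\xi\log2+O(\xi^2).
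\end{equation}

Finally let $r$ and $\kappa$ be arbitrary, and fix $\xi$ and $H$. The indices with $L_n\leq1$ and $L_n^\xi<H\kappa$ contribute at most $\xi H/(1-2^{-\xi})$ to $\sum_n\eps(L_n)$. Those with $L_n>1/H$ contribute at most $C\xi(1+\log H)$. The remaining indices form $J_H$. Thus (\ref{eq:mult1}) and (\ref{eq:mult3}) give
$$
\big|\log a_\infty-|J_H|\log\Lambda_*\big|\leq C\eta(H)|J_H|+C_{H,\xi}.
$$
The cardinality $|J_H|$ differs from $|\log(\kappa+r^\xi)|/(\xi\log2)$ by at most $C_{H,\xi}$. Letting first $\kappa+r^\xi\to0$ and then $H\to\infty$, we obtain (\ref{eq:b}) with $b_{N,\ell}=\log\Lambda_*/(\xi\log2)$. The estimate on $b_{N,\ell}$ follows from (\ref{eq:Lstar}).
\end{proof}

This proves (\ref{eq:summary}). The value $\beta_{2,0}=1$ agrees with the exact second-order exponent $2-\xi$, and $\beta_{3,1}=(d+4)/(d+2)$ is the value found in \cite{pumir}.

The numbers $\beta_{N,\ell}$ decrease strictly with $\ell$. After reducing $\xi_0$ we therefore have
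\begin{equation}
\label{eq:hier}
b_{N,\ell}>b_{N,\ell+2},\qquad\mbox{that is,}\qquad\zeta_{N,\ell}<\zeta_{N,\ell+2},
\end{equation}
whenever $\ell+2\leq N$. At each fixed order the least anisotropic component dominates at small scales. This is the hierarchy of exponents predicted in \cite{antonov,arad}.

\section{The Odd Moments and the Failure of Local Isotropy}
\label{sec:odd}

At odd orders there is no isotropic component, and local isotropy is tested by comparing $S_N$ with $S_2^{N/2}$.

\begin{proposition}
\label{prop:odd}
Let $N\geq3$ be odd and let $\xi$ be small enough, depending on $d$ and $N$. As $\kappa+r^\xi\to0$, uniformly in $\omega$,
\begin{equation}
\frac{S_N(r\omega)}{S_2(r\omega)^{N/2}}=(g\cdot\omega)\,(\kappa+r^\xi)^{-\alpha_N+o(1)},
\qquad\alpha_N=\frac{(N-1)^2-(d+2)}{2(d+2)}+O(\xi).
\end{equation}
If $(N-1)^2>d+2$, this ratio tends to $+\infty$ in every direction with $g\cdot\omega>0$. If $(N-1)^2<d+2$, it tends to zero.
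\end{proposition}

\begin{proof}
We have $P_1(u)=u$, and $P_\ell(u)/u$ is bounded on $[-1,1]$ for odd $\ell$. By Proposition \ref{prop:main} and (\ref{eq:hier}),
$$
S_N=r^Nc_{N,1}a_{N,1}\,(g\cdot\omega)(1+o(1)),\qquad S_2=r^2c_{2,0}a_{2,0}\,(1+o(1)).
$$
The result follows with $\alpha_N=b_{N,1}-\frac N2b_{2,0}$.
\end{proof}

In every dimension, therefore, some normalized odd moment diverges when $\xi$ is small. The fifth moment does so for $2\leq d\leq13$, with $\alpha_5=3/2+O(\xi)$ for $d=2$ and $\alpha_5=11/10+O(\xi)$ for $d=3$. This is compatible with (\ref{eq:hier}), which compares components of the same order. For $d=2$ and $N=3$ the leading term of $\alpha_N$ vanishes, and our estimate does not determine its sign.

\section{The Even Moments and the Gaussian Summation Rule}
\label{sec:even}

For a centered Gaussian increment and even $N$, summation over pairings would give $S_N=(N-1)!!\,S_2^{N/2}$. The pair interactions correct this rule by a factor $1+O(\xi)$ per octave, and the corrections accumulate at the following rate.

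\begin{proposition}
\label{prop:even}
Let $N\geq4$ be even and let $\xi$ be small enough, depending on $d$ and $N$. As $\kappa+r^\xi\to0$, uniformly in $\omega$,
\begin{equation}
\frac{S_N(r\omega)}{S_2(r\omega)^{N/2}}=(\kappa+r^\xi)^{-\alpha_N+o(1)},
\qquad\alpha_N=\frac{N(N-2)}{2(d+2)}+O(\xi).
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{eq:hier}) the component $\ell=0$ dominates in both structure functions, so $\alpha_N=b_{N,0}-\frac N2b_{2,0}$.
\end{proof}

Below the diffusive scale, for instance, the flatness grows like the power $4/(d+2)+O(\xi)$ of the P\'eclet number.

\section{The Randomly Forced Scalar}
\label{sec:forced}

The setting of \cite{gk,bgk96} has a random source instead of a mean gradient. We start from $\theta(0,\cdot)=0$ and add to the right-hand side of (\ref{eq:model}) the differential of a centered Gaussian field, independent of $W$, with covariance $\min(t,s)\chi(x-y)$. Here $\chi$ is a nonzero radial Schwartz function with $\hat\chi\geq0$.

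By Duhamel's formula and time reversal \cite{bgk98,fgv}, the increment at time $t$ is a centered Gaussian variable conditionally on $W$. Its conditional variance has the law of $\int_0^tQ_s\,ds$, where
$$
Q_s:=\iint\chi(x-y)\,\mu_s(dx)\mu_s(dy)\geq0 .
$$
For $N=2p$ the stationary structure function is thus
\begin{equation}
\label{def:Sf}
S^{\rm f}_N(r)=(N-1)!!\;\EE\Big[\Big(\int_0^\infty Q_s\,ds\Big)^p\Big].
\end{equation}
In this section constants may also depend on $\chi$.

\begin{proposition}
\label{prop:forced}
Let $N$ be even. If $\xi$ and $r$ are small enough, depending on $d$, $N$ and $\chi$, then for all $\kappa\in(0,1]$
\begin{equation}
c\,r^Na_{N,0}(r,\kappa)\leq S_N^{\rm f}(r)\leq C\,r^Na_{N,0}(r,\kappa).
\end{equation}
Consequently $S_N^{\rm f}(r)=r^{\zeta_{N,0}+o(1)}$ as $r\to0$ with $\kappa\leq r^\xi$. The exponent is the same as for a mean gradient, and
$$
\zeta_{N,0}=\frac N2(2-\xi)-\frac{N(N-2)}{2(d+2)}\,\xi+O(\xi^2).
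$$
\end{proposition}

\begin{proof}
Take $\ell=0$ and let $\chi_N(x):=\prod_{j=1}^p\chi(x_{2j-1}-x_{2j})$. By isotropy $\EE[Q_s^p]=\la M_s^\omega,\chi_N\ra$ does not depend on $\omega$. For $s=t_n+\tau L_n^2/\sigma(L_n)$ with $0\leq\tau\leq3$ it follows that
\begin{equation}
\label{eq:Qp}
\EE[Q_s^p]=\lambda_N\,r^NL_n^{-N}a_n\,\big\la\psi+y_n,\cP_\tau^{L_n}[\chi_N(L_n\cdot)]\big\ra .
\end{equation}
By (\ref{eq:mult1}) we have $a_n\leq Ca_\infty L_n^{-C\xi}$ if $L_n\leq1$, and $ca_\infty\leq a_n\leq Ca_\infty$ if $L_n\geq1$.

If $L_n\leq1$, the rule (\ref{eq:cancel}) allows us to subtract from $\chi_N$ its Taylor polynomial of degree $N-1$. The bracket in (\ref{eq:Qp}) is then at most $CL_n^N$, by (\ref{eq:expansion}) and the moment bound (\ref{eq:Z1}). If $L_n>1$, we use $|\chi_N(L_nz)|\leq C/(L_n|z_{12}|)$. By (\ref{eq:Z2}) the integral of the bracket over $\tau\in[0,3]$ is at most $C/L_n$. With Jensen's inequality in $\tau$ we get
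$$
\int_{t_n}^{t_{n+1}}\EE[Q_s^p]^{1/p}ds\leq C(r^Na_\infty)^{1/p}\times
\begin{cases}L_n^{2-C\xi}&\mbox{if }L_n\leq1,\\ L_n^{-1/p}&\mbox{if }L_n>1.\end{cases}
$$
Summing over $n$ and applying Minkowski's inequality gives the upper bound.

For the lower bound let $n$ be the index with $1\leq L_n<2$. By (K2) and (K3), the conditional mean of $\hat\mu_{t_n+s}(k)$ given $(K_u)_{u\leq t_n}$ is $e^{-(1+\kappa)s|k|^2/2}\hat\mu_{t_n}(k)$. Since $\hat\chi\geq0$, the conditional mean of $\int_0^1Q_{t_n+s}\,ds$ is at least $\iint\tilde\chi(x-y)\mu_{t_n}(dx)\mu_{t_n}(dy)$, where $\tilde\chi:=\chi*\phi_4$. Jensen's inequality and (\ref{eq:Qp}), applied to $\tilde\chi$, give
$$
S_N^{\rm f}(r)\geq\lambda_N\,r^NL_n^{-N}a_n\,\la\psi+y_n,\tilde\chi_N(L_n\cdot)\ra .
$$
The contribution of $\psi$ to the bracket is
$$
\frac1{\lambda_N}\int\Big(\frac{1}{(2\pi)^d}\int\hat\chi(k)\,L_n^2(\omega\cdot k)^2e^{-(2+L_n^2)|k|^2}dk\Big)^pd\omega\geq c .
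$$
By (\ref{eq:expansion}) the contribution of $y_n$ is at most $C(\xi+(3/4)^n)$ in absolute value. This is less than $c/2$ when $\xi$ and $r$ are small.
\end{proof}

\section{Conclusions}

We have derived the small-scale behavior of the structure functions of the Kraichnan model in the rough regime, at every order and in every angular sector. Over one octave the moment equation is close in $L^1$ to the equation for independent particles. This estimate can be iterated, and the pair interactions then determine the scaling exponents. We have deduced the persistence of anisotropy, the hierarchy of the angular exponents, and the equality of the even exponents for two different injection mechanisms.

The result has two limitations. The threshold $\xi_0$ depends on $d$ and $N$ and comes from a compactness argument, so we make no claim for a prescribed roughness such as $\xi=4/3$. Also, we determine the exponents but not the subpolynomial factors in (\ref{eq:summary}).

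\appendix

\section{The Rough Regime for the Velocity Covariance}
\label{app:a}

This appendix quantifies the weakness of the pair interaction (\ref{def:V}).

\begin{lemma}
\label{lem:V}
Uniformly in $\xi\leq1/4$, $\kappa\leq1$, $L>0$ and $x\neq0$ we have
\begin{align}
\label{eq:D}
&|\sD(x)-h(|x|)I|\leq C\xi\,h(|x|),\\
\label{eq:V1}
&|V_L(x)|\leq C\eps(L)\big(|x|^{-1/4}+|x|\big),\qquad|V_L(x)|\leq C\la x\ra^{1/4},\\
\label{eq:V2}
&|\nabla^pV_L(x)|\leq C_p\,\xi\,|x|^{-p}(1+|x|),\qquad p\geq1 .
\end{align}
For fixed $\xi$, if $L\to0$ and $\kappa L^{-\xi}\to0$, then $V_L\to I-\sD_*$ in $C^\infty_{\rm loc}(\RR^d\setminus\{0\})$.
\end{lemma}

\begin{proof}
Decompose (\ref{def:C}) smoothly into pieces $\sC_j$ with $|k|$ of order $2^j$, $j\in\mathbb{Z}$. Integration by parts and (\ref{eq:cxi}) give, for $p\geq0$,
$$
|\nabla^p\sC_j(x)|\leq C_p\,\xi\min(2^j,2^{-j\xi})\,2^{jp}(1+2^j|x|)^{-p-2}.
$$
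Summing over $j$ we find
$$
|\sC(x)|\leq C\xi|x|^{-1},\qquad
|\nabla^p\sC(x)|\leq C_p\,\xi|x|^{-p}\min(|x|^\xi,|x|^{-1})\quad\mbox{for }p\geq1 .
$$
This proves (\ref{eq:V2}), and also (\ref{eq:D}) for $|x|\geq1$.

If $x=\rho\omega$ with $\rho\leq1$ and $|\omega|=1$, then
$$
\rho^{-\xi}\sD(x)=c_\xi\int\big(1-\cos(k\cdot\omega)\big)\,\pk\,(\rho^2+|k|^2)^{-(d+\xi)/2}dk .
$$
Split the integral with a smooth radial cutoff into parts supported in $|k|\leq2$ and in $|k|\geq1$. The first part is $O(\xi)$. In the second part the term with the cosine is $O(\xi)$ after one integration by parts. The remaining term equals $c_\xi|\Sp|\frac{d-1}{d}(\xi^{-1}+O(1))I=I+O(\xi)$. This completes the proof of (\ref{eq:D}).

For $L\leq1$, (\ref{eq:D}) gives
$$
\sigma(L)|V_L(x)|\leq L^\xi\big(\big||x|^\xi-1\big|+C\xi|x|^\xi\big)\leq C\xi L^\xi\big(|x|^{-1/4}+|x|\big).
$$
For $L>1$ we have $\sigma(L)V_L(x)=\sC(Lx)$, and the preceding bounds imply $|\sC(x)|\leq C\xi|x|^{-1/4}$ for all $x$. This proves the first bound in (\ref{eq:V1}). The second follows from (\ref{eq:D}) and $h(L|x|)\leq h(L)\la x\ra^\xi$. Finally, the convergence of $V_L$ holds pointwise by (\ref{def:Dstar}), and it extends to derivatives by (\ref{eq:V2}).
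\end{proof}

\section{Proof of Proposition \ref{prop:exp}}
\label{app:b}

On the Banach space of signed measures with $\|\nu\|<\infty$ we define the exact and free steps by
$$
\la T_L\nu,F\ra:=2^N\la\nu,\cP_3^L[F(\cdot/2)]\ra,\qquad
\la U\nu,F\ra:=2^N\la\nu,\cG_3[F(\cdot/2)]\ra .
$$
Let $\cY$ be the closed subspace of measures that annihilate the polynomials of degree at most $N$ on $X$. By (\ref{def:nu}) and (\ref{eq:match}),
\begin{equation}
\label{eq:iter}
\nu_{n+1}=T_{L_n}\nu_n,\qquad\nu_n-a_n\psi\in\cY .
\end{equation}

We need coordinates for this decomposition. Set
$$
m(\nu):=-\frac1{(N-1)\,N!}\Big\la\nu,\big(g\cdot(z_1+\cdots+z_{N-1}-(N-1)z_N)\big)^N\Big\ra .
$$
The polynomial that defines $m$ is translation invariant, and its part that is linear in each point is $\prod_ig\cdot z_i$. Hence $m(\psi)=1$, and $m=0$ on $\cY$. Next let $\gamma$ be the standard Gaussian measure on $X$. We set $\Pi\nu:=\nu-q\gamma$, where $q$ is the unique polynomial of degree at most $N$ for which $\nu-q\gamma\in\cY$. Both $m$ and $\Pi$ are bounded for each of our two norms. The measure $\psi$ is a combination of derivatives of order $N$ of $\gamma$, so $\Pi\psi=0$.

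The proof proceeds as follows. The free step preserves $\psi$ and contracts $\cY$ (Lemma \ref{lem:U}). The interacting points stay close to independent Brownian motions (Lemma \ref{lem:Z}). As a result the exact step is close to the free one in $L^1$ (Lemma \ref{lem:T}), and the source term in (\ref{eq:amp}) is close to its free value (Lemma \ref{lem:Phi}). A contraction argument then gives the proposition. Throughout, $\xi$ is small enough, depending on $d$ and $N$.

\begin{lemma}
\label{lem:U}
We have $U\psi=\psi$, $U\cY\subset\cY$, and $\|U^ny\|\leq C2^{-n}\|y\|_{\rm w}$ for all $y\in\cY$ and $n\geq1$.
\end{lemma}

\begin{proof}
The heat flow turns $\phi_1$ into $\phi_4$ in (\ref{def:psi}). The dilation restores $\phi_1$ and produces a factor $2^{-N}$, so $U\psi=\psi$. The heat flow also preserves the space of polynomials of degree at most $N$, so $U\cY\subset\cY$.

Let $|F|\leq e^{|z|}$ and $\tilde F:=\cG_{1-4^{-n}}F$. Then
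$$
\la U^ny,F\ra=2^{nN}\la y,\tilde F(2^{-n}\cdot)\ra,\qquad|\nabla^{N+1}\tilde F|\leq Ce^{|z|}.
$$
Since $y\in\cY$, we may subtract from $2^{nN}\tilde F(2^{-n}\cdot)$ its Taylor polynomial of degree $N$ at the origin. The remainder and its gradient are bounded by $C2^{-n}\la z\ra^{N+1}e^{|z|/2}\leq C2^{-n}e^{|z|}$.
\end{proof}

Let $Z$ be the diffusion with generator $\cL_L$ started from $z\in X$. We write it as $dZ_\tau=A_L(Z_\tau)^{1/2}dB_\tau$, with $B$ a standard Brownian motion in $X$, and we set $Z^0_\tau:=z+B_\tau$. The initial points are allowed to coincide.

\begin{lemma}
\label{lem:Z}
Uniformly in $L$, $\kappa$, $\tau\leq3$ and $i\neq j$ we have
\begin{align}
\label{eq:Z1}
&\EE\big[e^{|Z_\tau|}\big]\leq Ce^{5|z|/4},\qquad\EE\big[\la Z_\tau\ra^p\big]\leq C_p\la z\ra^p\quad(p\geq1),\\
\label{eq:Z2}
&\EE\int_0^3|(Z_\tau)_{ij}|^{-3/2}d\tau\leq C\la z\ra,\\
\label{eq:Z3}
&\EE\big[|Z_\tau-Z_\tau^0|^6\big]^{1/6}\leq C\xi\la z\ra .
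\end{align}
The bounds (\ref{eq:Z1}) and (\ref{eq:Z2}) also hold for $Z^0$.
\end{lemma}

\begin{proof}
By (\ref{eq:V1}), $|A_L(z)|\leq C\la z\ra^{1/4}$. The function $f=\exp[(5/4-\tau/12)\la z\ra]$ therefore satisfies
$$
(\partial_\tau+\cL_L)f\leq\big(C\la z\ra^{1/4}-\la z\ra/12\big)f\leq Cf .
$$
Also $\cL_L\la z\ra^p\leq C_p\la z\ra^p$. It\^o's formula and localization give (\ref{eq:Z1}).

The separation $(Z_\tau)_{ij}$ has generator $(I-V_L(x)):\nabla^2$, and by (\ref{eq:D})
$$
I-V_L(x)=\frac{\sigma(L|x|)}{\sigma(L)}\big(I+O(\xi)\big),\qquad
\frac{\sigma(L|x|)}{\sigma(L)}\geq\max\Big(\min(|x|,1)^{1/4},\frac\kappa2\Big),
$$
where $\sigma(0)=\kappa$. For $0<\delta\leq1$ let $f_\delta(x):=(\delta^2+|x|^2)^{1/8}$. Since $d\geq2$,
$$
\Delta f_\delta\geq\tfrac1{16}(\delta^2+|x|^2)^{-7/8},\qquad|\nabla^2f_\delta|\leq C(\delta^2+|x|^2)^{-7/8}.
$$
For small $\xi$ it follows that
$$
(I-V_L):\nabla^2f_\delta\geq c\,\frac{\sigma(L|x|)}{\sigma(L)}\,(\delta^2+|x|^2)^{-7/8}.
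$$
By It\^o's formula and (\ref{eq:Z1}), the expected time integral of the right-hand side along the path is at most $C\la z\ra$. Now let $\delta\to0$. The limit of the right-hand side is infinite at $x=0$ and at least $c|x|^{-3/2}$ for $0<|x|\leq1$. This proves (\ref{eq:Z2}). For $Z^0$ the same two arguments apply with $V_L=0$.

Finally, in operator norm $|A_L^{1/2}-I|\leq|A_L-I|\leq C\sum_{i<j}|V_L(z_{ij})|$. The Burkholder--Davis--Gundy inequality and (\ref{eq:V1}) give
$$
\EE\big[|Z_\tau-Z_\tau^0|^6\big]\leq C\xi^6\sum_{i<j}\EE\int_0^3\big(|(Z_s)_{ij}|^{-3/2}+|Z_s|^6\big)ds\leq C\xi^6\la z\ra^6 .\qedhere
$$
\end{proof}

We denote by $X^\circ$ the open set of configurations in $X$ whose $N$ points are distinct.

\begin{lemma}
\label{lem:T}
The operators $T_L$ have the following properties.
\begin{itemize}
\item[(i)] In the operator norm associated with $\|\cdot\|$, $\delta(\xi):=\sup_{L,\kappa}\|T_L-U\|$ tends to zero as $\xi\to0$.
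\item[(ii)] $\|(T_L-U)\nu\|_{\rm w}\leq C\xi\|\nu\|$.
\item[(iii)] For fixed $\xi$ there is an operator $T_*$ on the subspace of absolutely continuous measures such that, for each such measure $\nu$, $\|T_L\nu-T_*\nu\|\to0$ as $L\to0$ and $\kappa L^{-\xi}\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $v(z)$ be the total variation norm of the difference between the laws of $Z_3$ and $Z_3^0$. The Cauchy--Schwarz inequality and (\ref{eq:Z1}) give
\begin{equation}
\label{eq:CS}
\|(T_L-U)\delta_z\|\leq C\,v(z)^{1/2}e^{5|z|/8}.
\end{equation}
Since $\|\delta_z\|=e^{|z|}$ and $v\leq2$, it suffices to show that $v\to0$ along any sequence of parameters for which $\xi\to0$ and the starting points converge, with $L$ and $\kappa$ arbitrary. Along such a sequence the law of $Z_3^0$ converges in total variation to a Gaussian law. By (\ref{eq:Z3}) the law of $Z_3$ converges weakly to the same limit. By Lemma \ref{lem:V}, $A_L\to I$ in $C^\infty_{\rm loc}(X^\circ)$. Lemma \ref{lem:tech} below turns the weak convergence into convergence in total variation.

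(ii) If $|\nabla F|\leq e^{|z|}$, then by (\ref{eq:Z1}) and (\ref{eq:Z3})
\begin{align*}
\big|\EE[F(Z_3/2)-F(Z_3^0/2)]\big|
&\leq\EE\big[|Z_3-Z_3^0|\big(e^{|Z_3|/2}+e^{|Z_3^0|/2}\big)\big]\\
&\leq C\xi\la z\ra e^{5|z|/8}\leq C\xi e^{|z|}.
\end{align*}

(iii) By Lemma \ref{lem:V}, $A_L$ converges in $C^\infty_{\rm loc}(X^\circ)$ to the matrix $A_*$ defined for $u\in X$ by
$$
u\cdot A_*(z)u=-\sum_{i,j}u_i\cdot\sD_*(z_{ij})u_j
=c_\xi\int\Big|\pk\sum_ju_je^{ik\cdot z_j}\Big|^2|k|^{-d-\xi}dk .
$$
If this quantity vanishes, the distribution $\sum_ju_j\delta_{z_j}$ is curl-free. For distinct points this forces $u=0$. Thus $A_*$ is smooth and positive definite on $X^\circ$, and it defines a diffusion $Z^*$ up to the exit time from $X^\circ$.

This exit time is infinite. There is no explosion, because $|A_*|\leq C\la z\ra^{1/4}$. To exclude collisions, note that $\sD_*$ is isotropic, divergence-free and homogeneous of degree $\xi$. The distance $\rho$ between two points therefore has a generator proportional to $\rho^{1-d}\partial_\rho\,\rho^{d-1+\xi}\partial_\rho$. Hence $\rho^{2-d-\xi}$ is a positive local martingale, so it is almost surely bounded along the path. As $2-d-\xi<0$, $\rho$ stays away from zero.

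For $z\in X^\circ$ the law of $Z_3$ now converges weakly to that of $Z_3^*$. Indeed $A_L^{1/2}\to A_*^{1/2}$ in $C^1_{\rm loc}(X^\circ)$, so the usual stability estimate for stochastic differential equations applies up to the exit from any compact subset of $X^\circ$. By Lemma \ref{lem:tech} the limit law has a density and the convergence holds in total variation. The bound (\ref{eq:Z1}) passes to the limit. Define $T_*$ as $T_L$, with $Z^*$ in place of $Z$. The analogue of (\ref{eq:CS}) for $T_L-T_*$ and dominated convergence give the claim.
\end{proof}

\begin{lemma}
\label{lem:Phi}
Uniformly in $L$ and $\kappa$ we have
\begin{align}
\label{eq:Phi1}
&\int_0^3\cP_\tau^L|\Phi_L|\,d\tau\leq C\eps(L)e^{|z|},\\
\label{eq:Phi2}
&\Big|\int_0^3\cP_\tau^L\Phi_L\,d\tau-\Psi_L\Big|\leq C\xi^2e^{|z|},\qquad
|\Psi_L|+|\nabla\Psi_L|\leq C\xi e^{|z|}.
\end{align}
\end{lemma}

\begin{proof}
By (\ref{eq:V1}), $|\Phi_L(z)|\leq C\eps(L)(1+|z_{12}|^{-1/4})\la z\ra^N$. The Cauchy--Schwarz inequality, (\ref{eq:Z1}) and (\ref{eq:Z2}) then give (\ref{eq:Phi1}) and the bound on $|\Psi_L|$.

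Since $d\geq2$, two nonzero points $x,x'\in\RR^d$ can be joined by a path of length at most $C|x-x'|$ that avoids the open ball of radius $\min(|x|,|x'|)$ about the origin. Integrating (\ref{eq:V2}) along this path and using (\ref{eq:V1}), we get
$$
|\Phi_L(z)-\Phi_L(z')|\leq C\xi\,|z-z'|\,\big(1+|z_{12}|^{-1}+|z'_{12}|^{-1}\big)\,\big(\la z\ra+\la z'\ra\big)^N .
$$
We evaluate this at $(Z_\tau,Z_\tau^0)$ and apply H\"older's inequality, in probability and time, with exponents $6$, $3/2$ and $6$ for the three factors. By Lemma \ref{lem:Z} the result is at most $C\xi^2\la z\ra^{N+2}$, which proves the first bound in (\ref{eq:Phi2}). The same argument at $(z+B_\tau,z'+B_\tau)$ shows that $\Psi_L$ is locally Lipschitz, with $|\nabla\Psi_L|\leq C\xi\la z\ra^{N+1}$.
\end{proof}

With these lemmas we can complete the argument.

\begin{proof}[Proof of Proposition \ref{prop:exp}]
{\it Step 1: the remainder stays bounded.}
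By Lemma \ref{lem:U}, $\|y\|':=\sup_{n\geq0}2^n\|U^ny\|$ is a norm on $\cY$ equivalent to $\|\cdot\|$, and $\|Uy\|'\leq\frac12\|y\|'$. Let $y_0:=\nu_0-\psi\in\cY$, and let $\cB$ be the closed ball of radius $1+\|y_0\|'$ about zero in $(\cY,\|\cdot\|')$. This radius is bounded in terms of $d$ and $N$.

For an operator $T$ with $\|T-U\|\leq\delta(\xi)$ and for $y\in\cB$, define
$$
\Lambda_T(y):=m\big(T(\psi+y)\big),\qquad\Gamma_T(y):=\frac{\Pi T(\psi+y)}{\Lambda_T(y)} .
$$
We have $m(U(\psi+y))=1$ and $\Pi U(\psi+y)=Uy$. The maps $\Lambda_T-1$ and $\Gamma_T-U$ are therefore bounded by $C\delta(\xi)$ on $\cB$, with Lipschitz constants at most $C\delta(\xi)$. By Lemma \ref{lem:T}(i) we can choose $\xi_0$ so that $\Lambda_T\geq2/3$ and $\Gamma_T$ maps $\cB$ into itself with Lipschitz constant at most $3/4$.

By (\ref{eq:iter}) we have $a_{n+1}=m(\nu_{n+1})$ and $\nu_{n+1}-a_{n+1}\psi=\Pi\nu_{n+1}$. Writing $T_n$ for $T_{L_n}$, we find by induction that
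$$
\nu_n=a_n(\psi+y_n),\qquad a_n>0,\qquad y_n\in\cB,
$$
with $\Lambda_n=\Lambda_{T_n}(y_n)$ and $y_{n+1}=\Gamma_{T_n}(y_n)$.

{\it Step 2: the remainder is small in the weak norm.}
The recursion reads
$$
y_{n+1}=\Lambda_n^{-1}(Uy_n+f_n),\qquad f_n:=\Pi(T_n-U)(\psi+y_n)\in\cY .
$$
By Lemma \ref{lem:T}(ii), $\|f_n\|_{\rm w}\leq C\xi$. We iterate the recursion and use Lemma \ref{lem:U} and $\Lambda_n^{-1}\leq3/2$:
$$
\|y_n\|_{\rm w}\leq C(3/4)^n+C\xi\sum_{j\geq0}(3/4)^j .
$$
This completes the proof of (\ref{eq:expansion}).

{\it Step 3: the multipliers.}
The bound (\ref{eq:mult1}) follows from (\ref{eq:amp}), (\ref{eq:Phi1}) and $\|\nu_n\|\leq Ca_n$, after reducing $\xi_0$ if necessary. By (\ref{eq:amp}) and (\ref{eq:Phi2}),
$$
\Lambda_n-1=\Big\la\psi+y_n,\int_0^3\cP_\tau^{L_n}\Phi_{L_n}d\tau\Big\ra
=\la\psi,\Psi_{L_n}\ra+O\big(\xi\|y_n\|_{\rm w}\big)+O(\xi^2),
$$
which gives (\ref{eq:mult2}).

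{\it Step 4: the inertial range.}
Fix $\xi\leq\xi_0$. As a strong limit of the $T_L$, the operator $T_*$ satisfies $\|T_*-U\|\leq\delta(\xi)$ on absolutely continuous measures. Thus $\Gamma_{T_*}$ is a contraction of the closed set of absolutely continuous elements of $\cB$. Let $y_*$ be its fixed point and $\Lambda_*:=\Lambda_{T_*}(y_*)$. By Lemma \ref{lem:T}(iii),
$$
\eta_0(H):=\sup\big\{\|(T_L-T_*)(\psi+y_*)\|:\ L\leq1/H,\ \kappa\leq L^\xi/H\big\}
$$
tends to zero as $H\to\infty$. For $n\in J_H$ we have
\begin{align*}
\|y_{n+1}-y_*\|'&\leq\tfrac34\|y_n-y_*\|'+C\eta_0(H),\\
|\Lambda_n-\Lambda_*|&\leq C\|y_n-y_*\|'+C\eta_0(H).
\end{align*}
Iterating the first inequality from $\min J_H$ and substituting in the second gives (\ref{eq:mult3}), with $\eta=C\eta_0$.
\end{proof}

It remains to prove the regularity statement used in Lemma \ref{lem:T}. It requires no information on the coefficients at configurations where two points coincide.

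\begin{lemma}
\label{lem:tech}
Let $p_j(\tau)$ be the law at time $\tau$ of a diffusion on $X$ with generator $\frac12A^{(j)}:\nabla^2$. Assume that $A^{(j)}$ converges in $C^\infty_{\rm loc}(X^\circ)$ to a matrix field that is positive definite on $X^\circ$. Assume also that $p_j(3)$ converges weakly to a probability measure $p$ with $p(X^\circ)=1$. Then $p$ has a density and $p_j(3)\to p$ in total variation.
\end{lemma}

\begin{proof}
The laws solve $\partial_\tau p_j=\frac12\nabla^2:(A^{(j)}p_j)$ in the sense of distributions on $(2,4)\times X^\circ$, and they have mass one at each time. On a relatively compact open subset of $X^\circ$, and for large $j$, these equations are uniformly parabolic and their coefficients are bounded in every $C^k$ norm. By interior parabolic regularity \cite{lsu,bkrs}, $p_j$ has a smooth density there. On compact subsets this density and its derivatives are bounded in terms of its local $L^1$ norm, hence uniformly in $j$.

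By the Arzel\`a--Ascoli theorem and weak convergence, the densities of $p_j(3)$ converge locally uniformly on $X^\circ$, and their limit is a density for $p$. Given $\delta>0$, choose a compact set $E\subset X^\circ$ with $p(E)\geq1-\delta$. Then $|p_j(3)-p|(E)\to0$. Since both measures have mass one, $\limsup_j|p_j(3)-p|(X)\leq2\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{aav}
L. Ts. Adzhemyan, N. V. Antonov, and A. N. Vasil'ev,
Renormalization group, operator product expansion, and anomalous scaling in a model of advected passive scalar,
Phys. Rev. E {\bf 58} (1998), 1823--1835.

\bibitem{antonov}
N. V. Antonov,
Anomalous scaling regimes of a passive scalar advected by the synthetic velocity field,
Phys. Rev. E {\bf 60} (1999), 6691--6707.

\bibitem{arad}
I. Arad, V. S. L'vov, E. Podivilov, and I. Procaccia,
Anomalous scaling in the anisotropic sectors of the Kraichnan model of passive scalar advection,
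Phys. Rev. E {\bf 62} (2000), 4904--4919.

\bibitem{abk}
S. Armstrong, A. Bou-Rabee, and T. Kuusi,
Superdiffusion and anomalous regularization in self-similar random incompressible flows,
arXiv:2601.22142.

\bibitem{bn}
G. Bal and A. Nair,
Complex Gaussianity of long-distance random wave processes,
arXiv:2402.17107.

\bibitem{bgk96}
D. Bernard, K. Gaw\c{e}dzki, and A. Kupiainen,
Anomalous scaling in the $N$-point functions of a passive scalar,
Phys. Rev. E {\bf 54} (1996), 2564--2572.

\bibitem{bgk98}
D. Bernard, K. Gaw\c{e}dzki, and A. Kupiainen,
Slow modes in passive advection,
J. Stat. Phys. {\bf 90} (1998), 519--569.

\bibitem{bkrs}
V. I. Bogachev, N. V. Krylov, M. R\"ockner, and S. V. Shaposhnikov,
{\it Fokker--Planck--Kolmogorov Equations},
AMS, Providence, 2015.

\bibitem{bkl}
J. Bricmont, A. Kupiainen, and G. Lin,
Renormalization group and asymptotics of solutions of nonlinear parabolic equations,
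Comm. Pure Appl. Math. {\bf 47} (1994), 893--922.

\bibitem{celani}
A. Celani, A. Lanotte, A. Mazzino, and M. Vergassola,
Universality and saturation of intermittency in passive scalar turbulence,
Phys. Rev. Lett. {\bf 84} (2000), 2385--2388.

\bibitem{cfkl}
M. Chertkov, G. Falkovich, I. Kolokolov, and V. Lebedev,
Normal and anomalous scaling of the fourth-order correlation function of a randomly advected passive scalar,
Phys. Rev. E {\bf 52} (1995), 4924--4941.

\bibitem{drivas}
T. D. Drivas,
Mathematical theorems on turbulence,
arXiv:2601.09619.

\bibitem{dgp}
T. D. Drivas, L. Galeati, and U. Pappalettera,
Anomalous dissipation and regularization in isotropic Gaussian turbulence,
arXiv:2509.10211.

\bibitem{ex}
G. L. Eyink and J. Xin,
Self-similar decay in the Kraichnan model of a passive scalar,
J. Stat. Phys. {\bf 100} (2000), 679--741.

\bibitem{fgv}
G. Falkovich, K. Gaw\c{e}dzki, and M. Vergassola,
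Particles and fields in fluid turbulence,
Rev. Mod. Phys. {\bf 73} (2001), 913--975.

\bibitem{fmv}
U. Frisch, A. Mazzino, and M. Vergassola,
Intermittency in passive scalar advection,
Phys. Rev. Lett. {\bf 80} (1998), 5532--5535.

\bibitem{ggm}
L. Galeati, F. Grotto, and M. Maurelli,
Anomalous regularization in Kraichnan's passive scalar model,
arXiv preprint, 2024.

\bibitem{gs}
J. Garnier and K. S\o lna,
Fourth-moment analysis for wave propagation in the white-noise paraxial regime,
Arch. Ration. Mech. Anal. {\bf 220} (2016), 37--81.

\bibitem{gk}
K. Gaw\c{e}dzki and A. Kupiainen,
Anomalous scaling of the passive scalar,
Phys. Rev. Lett. {\bf 75} (1995), 3834--3837.

\bibitem{haku}
V. Hakulinen,
Passive advection and the degenerate elliptic operators $M_n$,
Comm. Math. Phys. {\bf 235} (2003), 1--45.

\bibitem{kr68}
R. H. Kraichnan,
Small-scale structure of a scalar field convected by turbulence,
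Phys. Fluids {\bf 11} (1968), 945--953.

\bibitem{lsu}
O. A. Ladyzhenskaya, V. A. Solonnikov, and N. N. Ural'tseva,
{\it Linear and Quasilinear Equations of Parabolic Type},
AMS, Providence, 1968.

\bibitem{ljr02}
Y. Le Jan and O. Raimond,
Integration of Brownian vector fields,
Ann. Probab. {\bf 30} (2002), 826--873.

\bibitem{ljr04}
Y. Le Jan and O. Raimond,
Flows, coalescence and noise,
Ann. Probab. {\bf 32} (2004), 1247--1315.

\bibitem{lct}
L. Li, A. L. P. Considera, and S. Thalabard,
Simulating passive scalar advection in rough Kraichnan flows,
arXiv:2608.29321.

\bibitem{pumir}
A. Pumir,
Anomalous scaling behaviour of a passive scalar in the presence of a mean gradient,
Europhys. Lett. {\bf 34} (1996), 25--29; see also Europhys. Lett. {\bf 37} (1997), 529--534.

\bibitem{rowan}
K. Rowan,
The Obukhov--Corrsin spectrum of passive scalar turbulence through anomalous regularization,
arXiv:2512.02853.

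\bibitem{ss95}
B. I. Shraiman and E. D. Siggia,
Anomalous scaling of a passive scalar in turbulent flow,
C. R. Acad. Sci. Paris, S\'er. II {\bf 321} (1995), 279--284.

\bibitem{ss00}
B. I. Shraiman and E. D. Siggia,
Scalar turbulence,
Nature {\bf 405} (2000), 639--646.

\bibitem{sreeni}
K. R. Sreenivasan,
On local isotropy of passive scalars in turbulent shear flows,
Proc. R. Soc. Lond. A {\bf 434} (1991), 165--182.

\bibitem{sv}
D. W. Stroock and S. R. S. Varadhan,
{\it Multidimensional Diffusion Processes},
Springer, Berlin, 1979.

\bib:warhaft
\bibitem{warhaft}
Z. Warhaft,
Passive scalars in turbulent flows,
Annu. Rev. Fluid Mech. {\bf 32} (2000), 203--240.

\end{thebibliography}
\end{document}
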